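# Strong convergence of the MBO thresholding scheme through singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Swartz and Yip proved that the Merriman–Bence–Osher scheme converges to mean curvature flow, in the Hausdorff and BV senses, for a short time during which the flow is smooth. We prove such convergence for all time, with convergence of the energies, for generic initial data in every dimension. More precisely, it holds for all but countably many finite-perimeter superlevel sets of any nonnegative, continuous, compactly supported function, without passing to a subsequence. This proves a conjecture of Krämer and Laux. No genericity is needed when the singular set is small, which covers every non-fattening flow of a smooth closed surface in $\mathbb R^3$. We also prove an $O(h^{1/4})$ error bound valid through arbitrary singularities.

## 1. Introduction

Let $d\ge2$ and $G_h(x)=(4\pi h)^{-d/2}e^{-|x|^2/4h}$. The thresholding scheme [MBO] started from $E_0\subset\mathbb R^d$ is
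$$E_{k+1}=\{G_h*1_{E_k}>\tfrac12\},\qquad E^h(t)=E_{\lfloor t/h\rfloor}.$$
It decreases the energy [EO]
$$P_h(A)=\sqrt{\pi/h}\int_{A^c}G_h*1_A ,$$
which approximates the perimeter $P(A)$. The scheme *converges strongly* on $[0,T]$ if there are sets $E(t)$ such that, as $h\to0$,
$$\int_0^T|E^h(t)\triangle E(t)|\,dt\to0,\qquad \int_0^TP_h(E^h(t))\,dt\to\int_0^TP(E(t))\,dt. \tag{1}$$
The second condition says that no interface is hidden in the limit.

A family $E(t)$ is a *BV solution* of mean curvature flow if there is $V\in L^2(|D1_E|\,dt)$ with $\partial_t1_E=V|D1_E|$ and
$$\iint(\operatorname{div}X-\nu\cdot\nabla X\,\nu+V X\cdot\nu)\,|D1_E|\,dt=0$$
for all test fields $X$. Here $\nu$ is the outer normal.

### Previous results

- Evans [Ev] and Barles–Georgelin [BG] proved convergence to the level-set flow. This gives neither a rate nor convergence of the energies.
- K. Ishii [Is] proved the optimal Hausdorff rate $O(h)$ while the flow is smooth.
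- Swartz–Yip [SY] proved Hausdorff convergence, convergence of area, and convergence to a BV solution, for smooth data and a short time.
- Laux–Otto [LO1, LO2] proved, on a flat torus, that **if** $P(E_0)<\infty$ and (1) holds, then the limit is a BV solution and satisfies Brakke's inequality.
- Fuchs–Laux [FL] proved (1) through singularities for mean convex data.
- Evans–Spruck [ES2] and Ullrich–Laux [UL] showed that almost every level set of a well-prepared level-set flow is a unit-density Brakke flow and a BV solution, respectively. These results do not concern the scheme.
- Krämer–Laux [KL] proved energy convergence for a related continuous-time median filter with well-prepared data. They list the smooth and mean convex cases as the known cases for the MBO scheme, and conjecture that "also the MBO scheme converges strongly for generic initial conditions."

### New results

For bounded, uniformly continuous $g$, let $u$ be the viscosity solution [ES1, CGG, BSS] of
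$$u_t=|\nabla u|\operatorname{div}(\nabla u/|\nabla u|),\qquad u(\cdot,0)=g .$$
Write $u(t)=u(\cdot,t)$. If $0\le g\in C_c(\mathbb R^d)$, then $u$ is continuous with compact support in $\mathbb R^d\times[0,\infty)$. Given a level $r$, we start the scheme from $E_0=\{g>r\}$ and put
$$E(t)=\{u(t)>r\},\qquad \Gamma_t=\{u(t)=r\},\qquad \mathcal M=\{(x,t):u(x,t)=r\}.$$

**Theorem A.** *Let $0\le g\in C_c(\mathbb R^d)$. There is a countable set $\mathcal N$ such that, for every $r\in(0,\infty)\setminus\mathcal N$ with $P(E_0)<\infty$, the following hold as $h\to0$.*

*(a) For almost every $t>0$,*
$$|E^h(t)\triangle E(t)|\to0\quad\text{and}\quad P_h(E^h(t))\to P(E(t)). \tag{2}$$
*The scheme converges strongly on every interval $[0,T]$.*

*(b) The tracks $\mathcal M_h=\{(x,t):x\in\partial E^h(t)\}$ converge to $\mathcal M$ in Hausdorff distance.*

*(c) $E(t)$ is a BV solution for all time.*

**Corollary A′.** *In the space of bounded open sets with smooth boundary, with the $C^\infty$ topology, the initial sets for which the scheme converges strongly on every $[0,T]$ form a residual set.*

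Thus the conjecture of [KL] holds both along every foliation and in the sense of Baire category.

The next theorem concerns individual initial data. Call a point of $\mathcal M$ *regular* if, near it, $\Gamma_t$ is a smooth mean curvature flow with $u>r$ on one side and $u<r$ on the other. Let $\Sigma$ be the closed set of remaining points of $\mathcal M$.

**Theorem B.** *Let $0\le g\in C_c(\mathbb R^d)$ and $r>0$, and let $E_0$ be a smooth domain with $\partial E_0=\Gamma_0$. Assume that*

- *$\Sigma\cap\{t\le T\}$ has zero $(d-1)$-dimensional parabolic Hausdorff measure;*
- *$\mathcal H^{d-1}(\Gamma_t\cap B_\rho)\le C\rho^{d-1}$ for all balls $B_\rho$ and all $t\le T$.*

*Then (2) holds for every $t\in[0,T]$, and $E(t)$ is a BV solution on $[0,T]$.*

This applies to every smooth flow for every $T$ before the first singular time. By White's bound on the singular set [W], it also recovers the mean convex case. Combined with the regularity theory of Bamler–Kleiner [BK], it gives the following.

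**Corollary B′.** *Let $E_0\subset\mathbb R^3$ be a bounded smooth domain whose boundary does not fatten under level-set flow. Then (2) holds for every $t\ge0$, and conclusions (b) and (c) of Theorem A hold.*

Our last result is a rate that needs no assumption on the flow.

**Theorem C.** *There is $C=C(d)$ with the following property. Let $g$ be bounded with modulus of continuity $\omega$, let $t=kh$, and put $\delta=\omega\big(C(th)^{1/4}\big)$. Then for every $r$,*
$$\{u(t)>r+\delta\}\subset E_k\subset\{u(t)\ge r-\delta\}.$$

Unlike [SY], we use the comparison principle. We do not claim that the discrete interfaces stay smooth through singularities, that the exceptional set $\mathcal N$ can be removed, or that the exponent $1/4$ is optimal.

**Idea of the proof.** Energy convergence follows if the scheme dissipates at least as much energy as the limit loses. We split the discrete dissipation into the part spent where the set retreats and the part spent where it advances. Now move a competitor backward in time, keeping it between an inner and an outer level. Its perimeter grows by at most the retreat dissipation of the inner level plus the advance dissipation of the outer level. An elementary fact about arbitrary real functions lets the two levels merge, outside a countable set.

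## 2. An approximate avoidance principle

In this section we prove Theorem C. The interposition of a graph between two sets is modelled on Ilmanen's proof of the avoidance principle [Il].

Put $n=d-1$. Let $Z$ be one of the closed space-time sets $\{u\le s\}$ or $\{u\ge s\}$, with time slices $Z_t$. We use two standard facts [ES1, BSS]. The first is comparison with shrinking spheres. The second says that $1_Z$ is a viscosity subsolution.

**(Z1)** For $t'<t$, every point of $Z_t$ is within $\sqrt{2n(t-t')}$ of $Z_{t'}$.

**(Z2)** Suppose $(x_0,t_0)\in Z$ with $t_0>0$, and $\varphi$ is smooth near this point with $\nabla\varphi\neq0$. If the restriction of $\varphi$ to $Z\cap\{t\le t_0\}$ has a local minimum there, then at that point
$$\varphi_t\le\Delta\varphi-D^2\varphi(\nabla\varphi,\nabla\varphi)/|\nabla\varphi|^2.$$

Both facts are invariant under rigid motions, time shifts and parabolic scaling, so we first take $h=1$. Write points as $(y,z)\in\mathbb R^n\times\mathbb R$, and let $\langle y\rangle=(1+|y|^2)^{1/2}$. For large $\rho$, put $\varepsilon=1/\rho$ and $Q=\overline{B_{\rho/4}(0)}$.

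**Lemma 1.** *For each $A$ there is $C_A=C(A,d)$ such that the following holds for $\rho\ge C_A$. Let $f:\mathbb R^n\to\mathbb R$ be locally Lipschitz with $|\nabla f|\le A\varepsilon\langle y\rangle$. Let $v(y,t)$ be its evolution by the heat semigroup on $\mathbb R^n$, and let $m=v(0,1)$.*

*(i) If $F\cap Q\subset\{z\le f(y)\}$ and $(G_1*1_F)(0)\ge\frac12$, then $m\ge-C_A\varepsilon^3$.*

*(ii) If $Z_0\cap Q\subset\{z\ge f(y)\}$ and $0\in Z_1$, then $m\le C_A\varepsilon^3$.*

*Proof.* Constants depend only on $A$ and $d$. Raising $f$ by a constant in (i), or lowering it in (ii), preserves the hypotheses. It therefore suffices to treat $|m|\le\varepsilon$. In that case $|f|\le C\varepsilon\langle y\rangle^2$.

(i) The one-dimensional Gaussian distribution function satisfies $\Phi(z)=\frac12+z/\sqrt{4\pi}+O(|z|^3)$ on $\mathbb R$. The Gaussian mass outside $Q$ is $O(\varepsilon^3)$. Hence
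$$\tfrac12\le\int_{\mathbb R^n}(4\pi)^{-n/2}e^{-|y|^2/4}\,\Phi(f(y))\,dy+C\varepsilon^3\le\tfrac12+\frac m{\sqrt{4\pi}}+C\varepsilon^3 .$$

(ii) For $0<t\le1$, the heat kernel representation gives
$$|v-f|+|\nabla v|+\sqrt t\,|D^2v|\le C\varepsilon\langle y\rangle .$$
Let $\psi=e^{L\sqrt t}\langle y\rangle^4$. Choose $L=L(d)$ so large that
$$\psi_t-\operatorname{tr}(aD^2\psi)\ge\psi/\sqrt t\qquad(0<t\le1)$$
for all symmetric matrices $0\le a\le I$. Put $w=v-B\varepsilon^3\psi$. The constant $B\ge1$ is fixed below, and $\rho$ is then taken so large that $B\sqrt\varepsilon\le1$.

Suppose that $z-w$ has a negative minimum on $Z\cap(\frac12Q\times[0,1])$, attained at $(y,z,t)$. By hypothesis $t>0$. By (Z1), and since $|\nabla f|\le C$ for $|y|\le\rho$,
$$f(y)-C\le z<w\le f(y)+C-B\varepsilon^3\psi .$$
Thus $\langle y\rangle\le C\rho^{3/4}$ and $|z|\le C\rho^{1/2}$, so $(y,z)$ is interior to $\frac12Q$. Moreover,
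$$|\nabla w|\le C\varepsilon\langle y\rangle+CB\varepsilon^3\langle y\rangle^3\le C\varepsilon\langle y\rangle,$$
with $C$ independent of $B$.

Let $a=I-\nabla w\otimes\nabla w/(1+|\nabla w|^2)$. Property (Z2), applied to $\varphi=z-w$, gives
$$0\le w_t-\operatorname{tr}(aD^2w)\le|\nabla w|^2|D^2v|-\frac{B\varepsilon^3\psi}{\sqrt t}\le(C-B)\frac{\varepsilon^3\langle y\rangle^4}{\sqrt t}.$$
This is a contradiction once $B>C$. The minimum is therefore nonnegative. Evaluating at $(0,0,1)$ gives $m\le Be^L\varepsilon^3$. ∎

**Lemma 2.** *There is $C_0=C_0(d)$ such that, for every closed set $F$ and $F'=\{G_h*1_F\ge\frac12\}$,*
$$\operatorname{dist}(F',Z_{t+h})^4\ge\operatorname{dist}(F,Z_t)^4-C_0h^2 .$$

*Proof.* Take $h=1$ and $t=0$. We may assume that $\rho=\operatorname{dist}(F,Z_0)$ is finite and large. Let $p\in F'$ and $q\in Z_1$, and suppose that $\gamma=\rho-|p-q|>0$. It suffices to prove $\gamma\le C\varepsilon^3$, because $(\rho-C\rho^{-3})^4\ge\rho^4-4C$.

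The point $p$ is within distance $C$ of $F$, by Gaussian decay. The point $q$ is within distance $C$ of $Z_0$, by (Z1). Hence $\gamma\le C$. Choose coordinates with $p=0$ and $q=(0,\rho-\gamma)$. The compact sets $F\cap Q$ and $(Z_0-q)\cap Q$ are nonempty.

For $(y',z')$ in the first set and $(y'',z'')$ in the second, the number $\rho-\gamma+z''-z'$ is positive. It is therefore at least $(\rho^2-|y''-y'|^2)^{1/2}$, and so
$$z''-z'\ge\gamma-\varepsilon|y''-y'|^2. \tag{3}$$
Define
$$f(y)=\max_{F\cap Q}\big(z'-3\varepsilon|y-y'|^2\big),\qquad \tilde f(y)=\min_{(Z_0-q)\cap Q}\big(z''+3\varepsilon|y-y''|^2\big).$$
By (3), $f+\gamma\le\tilde f$.

The set $F\cap Q$ lies below the paraboloid $f(0)+3\varepsilon|y|^2$, and $(Z_0-q)\cap Q$ lies above $\tilde f(0)-3\varepsilon|y|^2$. Lemma 1 for these paraboloids gives
$$-C\varepsilon\le f(0)\le\tilde f(0)\le C\varepsilon.$$
Let $(y',z')$ and $(y'',z'')$ attain $f(0)$ and $\tilde f(0)$. By (3),
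$$\varepsilon\big(|y'|^2+|y''|^2\big)\le\tilde f(0)-f(0)\le C\varepsilon .$$
Using these two points as competitors at a general $y$, we obtain
$$-C\varepsilon\langle y\rangle^2\le f\le\tilde f\le C\varepsilon\langle y\rangle^2 .$$
Since $f+3\varepsilon|y|^2$ is convex, it follows that $|\nabla f|\le C\varepsilon\langle y\rangle$.

Now $F\cap Q$ lies below the graph of $f$, and $(Z_0-q)\cap Q$ lies above the graph of $f+\gamma$. Lemma 1 gives $m\ge-C\varepsilon^3$ and $m+\gamma\le C\varepsilon^3$. Hence $\gamma\le C\varepsilon^3$. ∎

**Proof of Theorem C.** Assume $k\ge1$. Choose $C$ with $C^4>C_0$, and let $\delta'>\delta$. Set
$$F_0=\{g\ge r\},\qquad F_{j+1}=\{G_h*1_{F_j}\ge\tfrac12\},\qquad Z=\{u\le r-\delta'\}.$$
Then $E_j\subset F_j$ for all $j$, and $\operatorname{dist}(F_0,Z_0)^4\ge C^4kh^2$. Applying Lemma 2 $k$ times shows that $F_k\cap Z_t=\emptyset$. Letting $\delta'\downarrow\delta$ gives the second inclusion. For the first, argue in the same way with $F_j=E_j^c$ and $Z=\{u\ge r+\delta'\}$. ∎

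From now on $0\le g\in C_c(\mathbb R^d)$, all levels are positive, and we set $E_{-1}=E_0$. By Theorem C and the uniform continuity of $u$, for each $T$ there are numbers $\delta_h\to0$ such that, at every level $r$,
$$\{u(t)>r+\delta_h\}\subset E_k\subset\{u(t)>r-\delta_h\}\qquad\text{if } 0\le t\le T,\ |t-kh|\le3h. \tag{4}$$
In particular, for small $h$ the iterates are empty after a fixed time. They also stay in any closed ball containing $E_0$, by comparison with half-spaces.

**Lemma 3.** *If every point of $\mathcal M$ lies in the space-time closures of both $\{u>r\}$ and $\{u<r\}$, then $\mathcal M_h\to\mathcal M$ in Hausdorff distance.*

*Proof.* By (4), $\mathcal M_h\subset\{|u-r|\le\delta_h\}$, which eventually lies in any given neighbourhood of $\mathcal M$.

Conversely, take a cylinder $B\times I$ around a point of $\mathcal M$, with $B$ a ball. By (4), for small $h$ it contains points of both discrete phases. Suppose it misses $\mathcal M_h$. Then each $E^h(t)$ with $t\in I$ either contains $B$ or is disjoint from $B$, and some single step changes one alternative into the other. This is impossible when the Gaussian centred at the centre of $B$ has more than half its mass in $B$. Compactness of $\mathcal M$ completes the proof. ∎

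## 3. One-sided dissipation

Put $c_h=\frac12\sqrt{\pi/h}$. For sets $A,B$ of finite measure, define the symmetric quantity
$$P_h(A,B)=c_h\iint G_h(x-y)|1_A(x)-1_B(y)|\,dx\,dy=c_h|B|+c_h\int_A(1-2G_h*1_B). \tag{5}$$
Then $P_h(A,A)=P_h(A)$. Two-step Lyapunov functions of this kind are classical for threshold networks [GFP]. Since $\widehat G_h\ge0$,
$$2P_h(A,B)-P_h(A)-P_h(B)=2c_h\int(1_A-1_B)\,G_h*(1_A-1_B)\ge0 . \tag{6}$$

We also need the standard facts (see [EO])
$$P_h(A)\le P(A),\qquad P(A)\le\liminf_{h\to0}P_h(A_h)\quad\text{if }|A_h\triangle A|\to0. \tag{7}$$
To see them, write
$$P_h(A)=\frac{\sqrt\pi}2\int G_1(z)\frac{\|1_A(\cdot+\sqrt hz)-1_A\|_{L^1}}{\sqrt h}\,dz,\qquad P(A)=\frac{\sqrt\pi}2\int G_1(z)\,|\partial_z1_A|(\mathbb R^d)\,dz .$$
Each difference quotient is bounded by the directional variation. The difference quotients of $1_{A_h}$ converge to $\partial_z1_A$ as distributions, so Fatou's lemma gives the lower bound.

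Run the scheme at level $s$. For $k\ge0$, define the *retreat* and *advance* dissipations
$$d_k^-=c_h\int_{E_{k-1}\setminus E_{k+1}}(1-2G_h*1_{E_k}),\qquad d_k^+=c_h\int_{E_{k+1}\setminus E_{k-1}}(2G_h*1_{E_k}-1).$$
Both integrands are nonnegative on their domains, by the definition of $E_{k+1}$.

Put $e_k=P_h(E_{k-1},E_k)$. By (5),
$$e_0=P_h(E_0),\qquad e_k-e_{k+1}=d_k^-+d_k^+ .$$
For $k\ge1$, formula (5) shows that $E_k$ minimizes $P_h(\cdot,E_{k-1})$. Hence $e_k\le P_h(E_{k-1})$. Together with (6), this yields
$$P_h(E_k)\le e_k\le P_h(E_{k-1}). \tag{8}$$

For $0\le a<b$, define
$$D^\pm(s;a,b)=\liminf_{h\to0}\sum_{k=\lfloor a/h\rfloor}^{\lfloor b/h\rfloor-1}d_k^\pm\ \in[0,\infty].$$
These quantities are superadditive:
$$D^\pm(s;a,b)+D^\pm(s;b,c)\le D^\pm(s;a,c).$$
At a level $r$ with $P(E_0)<\infty$, (7) and (8) give
$$\limsup_{h\to0}P_h(E^h(b))\le P(E_0)-D^-(r;0,b)-D^+(r;0,b). \tag{9}$$

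It remains to bound the dissipations from below. Write
$$\overline u_{a,b}(x)=\max_{a\le t\le b}u(x,t),\qquad \underline u_{a,b}(x)=\min_{a\le t\le b}u(x,t).$$
The next lemma plays the role that outward minimality plays for mean convex sets in [FL].

**Lemma 4 (sweeping).** *Suppose that $\{\overline u_{a,b}=s\}$ and $\{\underline u_{a,b}=s\}$ are Lebesgue null. Let $F$ be bounded and measurable.*

*(i) If $F\supset\{u(b)>s'\}$ for some $s'<s$, then*
$$P\big(F\cup\{\overline u_{a,b}>s\}\big)\le P(F)+D^-(s;a,b).$$

*(ii) If $F\subset\{u(b)>s'\}$ for some $s'>s$, then*
$$P\big(F\cap\{\underline u_{a,b}>s\}\big)\le P(F)+D^+(s;a,b).$$

*Proof.* Put $l=\lfloor a/h\rfloor$ and $m=\lfloor b/h\rfloor$.

(i) For small $h$, (4) gives $F\supset E_m\cup E_{m-1}$. Define, backward in time,
$$F_m=F_{m-1}=F,\qquad F_{k-1}=F_{k+1}\cup E_{k-1}\quad(k=m-1,\dots,l).$$
Then $F_k\supset E_k$ for all these indices. By (5) and $G_h\ge0$,
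$$\begin{aligned}P_h(F_{k-1},F_k)-P_h(F_{k+1},F_k)&=c_h\int_{E_{k-1}\setminus F_{k+1}}(1-2G_h*1_{F_k})\\&\le c_h\int_{E_{k-1}\setminus F_{k+1}}(1-2G_h*1_{E_k})\ \le\ d_k^- .\end{aligned}$$
The last inequality holds because $E_{k-1}\setminus F_{k+1}\subset E_{k-1}\setminus E_{k+1}$, and the integrand is nonnegative on the larger set. Summing and using (6) and (7), we get
$$\tfrac12\big(P_h(F_{l-1})+P_h(F_l)\big)\le P_h(F_{l-1},F_l)\le P(F)+\sum_{k=l}^{m-1}d_k^- .$$

Each of $F_{l-1}$ and $F_l$ is the union of $F$ with those $E_k$, $l-1\le k\le m$, whose index has a given parity. By (4), both sets lie between $F\cup\{\overline u_{a,b}>s+\delta_h\}$ and $F\cup\{\overline u_{a,b}>s-\delta_h\}$. Both therefore converge in measure to $F\cup\{\overline u_{a,b}>s\}$. Take the lower limit and use (7).

(ii) Now $F\subset E_m\cap E_{m-1}$ for small $h$. Put $F_m=F_{m-1}=F$ and $F_{k-1}=F_{k+1}\cap E_{k-1}$. Then $F_k\subset E_k$, and
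$$\begin{aligned}P_h(F_{k-1},F_k)-P_h(F_{k+1},F_k)&=c_h\int_{F_{k+1}\setminus E_{k-1}}(2G_h*1_{F_k}-1)\\&\le c_h\int_{F_{k+1}\setminus E_{k-1}}(2G_h*1_{E_k}-1)\ \le\ d_k^+ .\end{aligned}$$
By (4), $F_{l-1}$ and $F_l$ converge in measure to $F\cap\{\underline u_{a,b}>s\}$. Conclude as in (i). ∎

## 4. Generic levels

We need no regularity of $D^\pm$ as a function of the level. The following fact, which goes back to W. H. Young, is enough.

**Lemma 5.** *Let $S\subset\mathbb R$ and let $f:S\to[0,\infty]$ be arbitrary. All but countably many $r\in S$ have the following property: for every $\eta>0$, each of the intervals $(r-\eta,r)$ and $(r,r+\eta)$ contains some $s\in S$ with $f(s)\le f(r)+\eta$.*

*Proof.* Suppose the property fails to the right of $r$ for some $\eta$. Choose a rational $q\in(r,r+\eta)$, and choose $c\in\mathbb Q\cup\{\infty\}$ with $f(r)\le c\le f(r)+\eta$. Then
$$r=\max\{s\in S:s<q,\ f(s)\le c\}.$$
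So $r$ is determined by one of countably many pairs $(q,c)$. The left side is symmetric. ∎

Let $S_0$ be the set of $s>0$ such that:

- $\{\overline u_{a,b}=s\}$ and $\{\underline u_{a,b}=s\}$ are null for all rational $0\le a<b$;
- $\{g=s\}$ is null, and $\{u=s\}$ is null in space-time;
- $s$ is not a local maximum or local minimum value of $u$.

Each condition excludes only countably many levels. For the last one, note that a local extreme value is the maximum or minimum of $u$ on some member of a countable base of the topology.

Let $S_1\subset S_0$ consist of the points having the property in Lemma 5 for all the functions $D^\pm(\cdot\,;a,b)|_{S_0}$ with $a,b$ rational. Define $S_2\subset S_1$ in the same way, using the restrictions to $S_1$. Then $(0,\infty)\setminus S_2$ is countable.

**Proposition 6.** *Let $\alpha<r<\beta$ with $\alpha,\beta\in S_1$. Let $0<t<b$ with $b$ rational, and let $0<\eta<\alpha$. There is a set $F$ with*
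$$\{g>\beta+\eta\}\subset F\subset\{g>\alpha-\eta\}$$
*and*
$$P(F)\le P(\{u(t)>r\})+D^-(\beta;0,b)+D^+(\alpha;0,b)+\eta .$$

*Proof.* Put $\gamma=\min(r-\alpha,\beta-r)$. By uniform continuity, there are rational times $0=t_0<\dots<t_N<b$ such that $\|u(t_N)-u(t)\|_\infty<\gamma$ and
$$\overline u_i-\underline u_i<\gamma,\qquad\text{where }\ \overline u_i=\overline u_{t_{i-1},t_i},\quad \underline u_i=\underline u_{t_{i-1},t_i}.$$

Since $\alpha,\beta\in S_1$, we can choose levels in $S_0$, successively for $i=1,\dots,N$, with
$$\alpha-\eta<\alpha_1<\dots<\alpha_N<\alpha,\qquad \beta<\beta_N<\dots<\beta_1<\beta+\eta,$$
and
$$D^+(\alpha_i;t_{i-1},t_i)\le D^+(\alpha;t_{i-1},t_i)+\frac\eta{2N},\qquad D^-(\beta_i;t_{i-1},t_i)\le D^-(\beta;t_{i-1},t_i)+\frac\eta{2N}.$$
Set $\alpha_{N+1}=\alpha$ and $\beta_{N+1}=\beta$. The choice of the partition gives
$$\{\overline u_i>\beta_i\}\subset\{\underline u_i>\alpha\}. \tag{10}$$

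Define
$$F_N=\{u(t)>r\},\qquad F_i'=F_i\cup\{\overline u_i>\beta_i\},\qquad F_{i-1}=F_i'\cap\{\underline u_i>\alpha_i\}.$$
We show by downward induction that
$$\{u(t_i)>\beta_{i+1}\}\subset F_i\subset\{u(t_i)>\alpha_{i+1}\}. \tag{11}$$
This holds for $i=N$ by the choice of $t_N$. Assume it holds for some $i\ge1$.

Since $\beta_{i+1}<\beta_i$, Lemma 4(i) applies to $F_i$ at level $\beta_i$. By (10) and (11), $F_i'\subset\{u(t_i)>\alpha_{i+1}\}$. Since $\alpha_{i+1}>\alpha_i$, Lemma 4(ii) applies to $F_i'$ at level $\alpha_i$. Therefore
$$P(F_{i-1})\le P(F_i)+D^-(\beta_i;t_{i-1},t_i)+D^+(\alpha_i;t_{i-1},t_i). \tag{12}$$
By (10) we also have $\{\overline u_i>\beta_i\}\subset F_{i-1}\subset\{\underline u_i>\alpha_i\}$. This implies (11) for $i-1$.

Take $F=F_0$. The inclusions follow from (11). The perimeter bound follows by summing (12) and using superadditivity. ∎

**Proof of Theorem A.** Let $r\in S_2$ with $P(E_0)<\infty$. Fix $0<t<b$ with $b$ rational. By the definition of $S_2$, there are $\alpha^j\uparrow r$ and $\beta^j\downarrow r$ in $S_1$ with
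$$D^+(\alpha^j;0,b)\le D^+(r;0,b)+1/j,\qquad D^-(\beta^j;0,b)\le D^-(r;0,b)+1/j .$$
Apply Proposition 6 to these levels with $\eta=1/j$, for large $j$. The resulting sets converge in measure to $E_0$, because $\{g=r\}$ is null. Lower semicontinuity of perimeter gives
$$P(E_0)\le P(E(t))+D^-(r;0,b)+D^+(r;0,b).$$

Put $\bar e(t)=\limsup_{h\to0}P_h(E^h(t))$. By (9),
$$\bar e(b)\le P(E(t))\qquad\text{for all rational }b>t .$$
By (8), $\bar e$ is nonincreasing. Hence $\bar e(t)\le P(E(t))$ at every continuity point of $\bar e$.

For almost every $t$, the set $\Gamma_t$ is null. At such times, (4) gives $|E^h(t)\triangle E(t)|\to0$, and (7) gives
$$P(E(t))\le\liminf_{h\to0}P_h(E^h(t)).$$
This proves (2) for almost every $t$. Since $P_h(E^h(t))\le P(E_0)$, dominated convergence gives (1). This proves (a).

Part (b) follows from Lemma 3, because $r$ is not a local extreme value of $u$.

For (c), periodize $g$ with a large period. The solution $u(t)$ stays supported in a fixed ball, so the periodic solution is the periodization of $u$. Theorem C applies to periodic data. Section 3 and the argument above hold unchanged on the torus, with integrals over a period cell. Thus, outside a further countable set of levels, the periodic scheme satisfies (1) with the same limit $E(t)$. The theorem of Laux–Otto [LO1] quoted in the introduction shows that this limit is a BV solution. ∎

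**Proof of Corollary A′.** Near a smooth domain with boundary $\Gamma$, smooth domains are parametrized by normal graphs $w$ in an open subset of $C^\infty(\Gamma)$. Write $w=w_0+c$, with $w_0$ of mean zero and $c\in\mathbb R$. For fixed $w_0$, these domains are superlevel sets of a single function $g$. By Theorem A, strong convergence fails for only countably many $c$. By the Kuratowski–Ulam theorem, it remains to check that strong convergence is a Borel condition on $w$.

For bounded $A$, the set $\{G_h*1_A=\frac12\}$ is null, by analyticity. By induction, each $1_{E_k}$ depends continuously in $L^1$ on $(w,h)$ for $h>0$. Hence $1_{E^h}\in L^1(\mathbb R^d\times(0,T))$ and $\int_0^TP_h(E^h)\,dt$ are continuous in $(w,h)$. Their convergence as $h\to0$ can therefore be tested on rational $h$. It is a Borel condition, and the limits are Borel functions of $w$.

Finally, $\int_0^TP(E(t))\,dt$ is lower semicontinuous in $1_E$. So (1) is a Borel condition for each $T$. Integer values of $T$ suffice, since by (7) and Fatou's lemma, (1) on an interval implies (1) on its subintervals. ∎

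## 5. Flows with a small singular set

**Proof of Theorem B.** We work in $0\le t\le T$. At regular points let $H=\operatorname{div}\nu$, so that the outer normal velocity is $-H$. Write $H_\pm=\max(\pm H,0)$ and $D^\pm(a,b)=D^\pm(r;a,b)$. These dissipations are finite, by (9).

*Step 1: Lemma 4 applies at level $r$.* Each $\Gamma_t$ is Lebesgue null, by the area bound. Suppose that $\overline u_{a,b}(x)=r$ or $\underline u_{a,b}(x)=r$, with the extremum attained at time $t$. Then one of the following holds:

- $t\in\{a,b\}$;
- $(x,t)\in\Sigma$;
- $(x,t)$ is regular and has zero normal velocity.

Indeed, in any other case $u(x,\cdot)-r$ changes sign at $t$. The first two alternatives give null sets of points $x$. In the third, $x$ is a critical value of the projection of the smooth $d$-manifold $\mathcal M\setminus\Sigma$ to $\mathbb R^d$. These values form a null set by Sard's theorem.

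*Step 2: a local lower bound for the dissipation.* Let $\phi(x,t)\in[0,1]$ be smooth, vanish near $\Sigma\cap\{t\le T\}$, and equal $1$ outside a compact set. We claim that
$$D^-(0,t)+D^+(0,t)\ge\int_0^t\!\!\int_{\Gamma_{t'}}\big(\phi H^2-2|\nabla\phi||H|\big)\,d\mathcal H^{d-1}dt'. \tag{13}$$

Fix $[a,b]\subset[0,T]$ of small length $\tau$. Put
$$\phi_b=\phi(\cdot,b),\qquad U=\{\overline u_{a,b}>r\},\qquad L=\{\underline u_{a,b}>r\},$$
so that $L\subset E(b)\subset U$. For measurable $A$, the coarea formula gives
$$J(A):=|D(\phi_b1_A)|(\mathbb R^d)=\int_0^1P(A\cap\{\phi_b>\lambda\})\,d\lambda .$$
The functional $J$ is lower semicontinuous under local convergence in measure. If $A$ is smooth near $\operatorname{supp}\phi_b$, then $J(A)=\int_{\partial A}\phi_b+\int_A|\nabla\phi_b|$.

Let $W^\eta$ be the open $\eta$-neighbourhood of $\{u(b)\ge r\}$, and let $W_\eta=\{\operatorname{dist}(\cdot,E(b)^c)>\eta\}$. By compactness, for $0<\lambda<1$, Lemma 4(i) applies to $W^\eta\cup\{\phi_b\le\lambda\}$, and Lemma 4(ii) applies to $W_\eta\cap\{\phi_b>\lambda\}$.

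Integrate these inequalities in $\lambda$ and let $\eta\to0$. Near $\operatorname{supp}\phi_b$, the boundaries of $W^\eta$ and $W_\eta$ converge smoothly to $\Gamma_b$. We obtain
$$J(U^c)\le J(E(b)^c)+D^-(a,b),\qquad J(L)\le J(E(b))+D^+(a,b). \tag{14}$$

If $J(A)<\infty$, the absolutely continuous part of $D(\phi_b1_A)$ is $1_A\nabla\phi_b\,dx$, by locality of the approximate gradient. Testing the singular part with a field $X\in C_c^1$, $|X|\le1$, gives
$$J(A)\ge\int_A\big(|\nabla\phi_b|+\operatorname{div}(\phi_bX)\big). \tag{15}$$
Equality holds if, near $\operatorname{supp}\phi_b$, the set $A$ is smooth and $X$ is its outer normal on $\partial A$.

Choose $X$ equal to the gradient of the signed distance to $E(b)$ near all points of $\operatorname{supp}\phi_b$ within a small fixed distance of $\Gamma_b$. By compactness, this distance can be taken independent of $b$. Apply (15) to $U^c$ with $-X$, and to $L$ with $X$. Together with (14), this gives
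$$D^-(a,b)\ge\int_{U\setminus E(b)}\big(\phi_b\operatorname{div}X-2|\nabla\phi_b|\big),\qquad D^+(a,b)\ge\int_{E(b)\setminus L}\big(-\phi_b\operatorname{div}X-2|\nabla\phi_b|\big).$$

Near $\operatorname{supp}\phi_b$ and for $t'\in[a,b]$, the surface $\Gamma_{t'}$ is the normal graph over $\Gamma_b$ of $(b-t')H+O(\tau^2)$. There, $U\setminus E(b)$ is a normal layer of thickness $\tau H_++O(\tau^2)$, and $E(b)\setminus L$ is a normal layer of thickness $\tau H_-+O(\tau^2)$. In both layers $\operatorname{div}X=H+O(\tau)$. All errors are uniform in $b$. Hence
$$D^-(a,b)+D^+(a,b)\ge\tau\int_{\Gamma_b}\big(\phi H^2-2|\nabla\phi||H|\big)-C_\phi\tau^2 .$$
Sum over a partition of $[0,t]$, use superadditivity, and let the mesh tend to zero. This proves (13).

*Step 3: removing the cutoff.* Given $\kappa>0$, cover the compact set $\Sigma\cap\{t\le T\}$ by finitely many open parabolic cylinders of radii $\rho_i$, with $\sum\rho_i^{d-1}<\kappa$. Choose smooth $\chi_i\in[0,1]$, equal to $1$ on the $i$th cylinder and supported in its double, with
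$$|\nabla\chi_i|^2+|\partial_t\chi_i|\le C\rho_i^{-2}.$$
Let $\zeta=\vartheta(\sum\chi_i^2)$, where $\vartheta$ is smooth with values in $[0,1]$, $\vartheta(0)=1$, and $\vartheta=0$ on $[1,\infty)$. By Cauchy–Schwarz,
$$|\nabla\zeta|^2+|\partial_t\zeta|\le C\sum_i\big(|\nabla\chi_i|^2+|\partial_t\chi_i|\big).$$
The area bound now gives
$$\int_0^T\!\!\int_{\Gamma_t}\big(|\nabla\zeta|^2+|\partial_t\zeta|\big)+\int_{\Gamma_0}(1-\zeta^2)\le C\kappa .$$

Take $\phi=\zeta^2$ and put $Y=\int_0^t\int_{\Gamma_{t'}}\phi H^2$. For $0<\theta<\frac12$ we have $|\nabla\phi||H|\le\theta\phi H^2+\theta^{-1}|\nabla\zeta|^2$. So (13) gives
$$D^-(0,t)+D^+(0,t)\ge(1-2\theta)Y-C\kappa/\theta .$$

The flow is smooth on the support of $\phi$, so
$$\frac d{dt}\int_{\Gamma_t}\phi=\int_{\Gamma_t}\big(\partial_t\phi-H\,\nu\cdot\nabla\phi-\phi H^2\big).$$
Regular points belong to the reduced boundary, so $\int_{\Gamma_t}\phi\le P(E(t))$. Integration in time yields
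$$P(E_0)-P(E(t))\le(1+\theta)Y+C\kappa/\theta .$$
Eliminate $Y$, let $\kappa\to0$, and then let $\theta\to0$. We obtain
$$P(E_0)-P(E(t))\le D^-(0,t)+D^+(0,t).$$

By (9), $\limsup_{h\to0}P_h(E^h(t))\le P(E(t))$. Since $\Gamma_t$ is null, (4) and (7) give the rest of (2). The same proof works on a large torus, so [LO1] shows as before that $E(t)$ is a BV solution. ∎

**Proof of Corollary B′.** Choose $g$ and $r$ with $\{g>r\}=E_0$ and $\{g=r\}=\partial E_0$. We use the following results of Bamler–Kleiner [BK] for a smooth closed embedded surface in $\mathbb R^3$.

- The outermost and innermost flows, which are the space-time boundaries of $\{u\ge r\}$ and $\{u\le r\}$, are supports of multiplicity-one Brakke flows. They are smooth outside a closed set of parabolic Hausdorff dimension at most $1$.
- The fattening time equals the discrepancy time. Thus, without fattening, both flows coincide with $\mathcal M$.

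By the second statement, every point of $\mathcal M$ lies in the closure of both phases. So Lemma 3 applies, and every smooth point of $\mathcal M$ is regular in our sense. By the first statement, $\Sigma$ has zero two-dimensional parabolic Hausdorff measure. The area bound follows from Huisken's monotonicity formula for Brakke flows. Theorem B therefore applies for every $T$. ∎
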